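\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{pro}{Proposition}
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem*{dei}{Definition}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bi}{\mathcal{A}ss\mathcal{B}i}
\newcommand{\Com}{\mathcal{C}om}
\newcommand{\Qo}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Conf}{\mathsf{Conf}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\p}{\partial}
\newcommand{\ot}{\otimes}

\title{Little 3-cubes and the deformation theory of associative bialgebras}
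\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Deligne conjecture for associative bialgebras, over any commutative ring and with no hypothesis on the bialgebra. An explicit dg operad, spanned by configurations of rectangles, acts on the Gerstenhaber--Schack complex. It contains the cup product, and we show that it is weakly equivalent to the chain operad of little $3$-cubes.

The result extends to the deformation complex of every homotopy bialgebra and, in the presence of a unit and a counit, to the full Gerstenhaber--Schack complex. The $L_\infty$-operations of Merkulov and Vallette belong to our operad. In characteristic zero, they form the $L_\infty$-structure underlying the $E_3$-structure.
\end{abstract}

\maketitle

\section*{Introduction}

A deformation complex often carries much more than a Lie structure. The basic example is the Hochschild complex of an associative algebra, where the bracket and the cup product are two parts of an action of the little squares operad. The purpose of this paper is to prove the corresponding statement for associative bialgebras, with little $3$-cubes in place of little squares.

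Deformations of a bialgebra are governed by the complex of Gerstenhaber and Schack \cite{GS}. Merkulov and Vallette \cite{MV} attached an $L_\infty$-algebra to every morphism of prop(erad)s, and proved that this construction gives an $L_\infty$-structure on the Gerstenhaber--Schack complex; see also Markl \cite{Ma2}. They expected their higher operations to play a part in a Deligne conjecture for bialgebras. Let $\Bi$ be the prop(erad) of associative bialgebras and $\Qo$ any dg prop(erad) over a commutative ring. We prove the following.
\begin{itemize}
\item An explicit $E_3$-operad $\cN$ acts on the Gerstenhaber--Schack complex of every morphism $\Bi\to\Qo$, and its product is the cup product (Theorem~\ref{thmN}).
\item An $E_3$-operad $\cN_\infty$, with a quasi-isomorphism to $\cN$, acts on the deformation complex of every morphism $\Bi_\infty\to\Qo$ from a minimal model. The $L_\infty$-operations of \cite{MV} are elements of $\cN_\infty$. In characteristic zero, they represent the canonical morphism from the shifted $L_\infty$-operad to $E_3$ (Theorem~\ref{thmL}).
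\item For a bialgebra with unit and counit, the full complex is a unital $E_3$-algebra, compatibly with the first statement (Theorem~\ref{thmU}).
\end{itemize}
The number $3$ cannot be increased (\S\ref{sharp}). It matters that the product and the $L_\infty$-structure are identified simultaneously: in characteristic zero $E_3$ is formal, so any shifted $L_\infty$-algebra underlies some $E_3$-algebra with zero product.

The closest earlier results assume characteristic zero and restrict the bialgebra. Shoikhet \cite{Sh} constructed a weak Leinster $(2,1)$-algebra structure on the complex of a \emph{Hopf} algebra, leaving open the passage to an action of little cubes. Hinich and Lemberg \cite{HL} raised the problem of comparing such a structure with the bracket of \cite{MV}. Ginot and Yalin \cite{GY} obtained, by $\infty$-categorical methods, an $E_3$-structure refining the deformation $L_\infty$-structure for \emph{pointed conilpotent} homotopy bialgebras. Fiorenza and Kowalzig \cite{FK} treat the cohomology of finite-dimensional Hopf algebras. The chain-level problem for a general bialgebra is recorded as open in \cite{PS}. We need no antipode, unit, counit, conilpotency or finiteness, and we work over $\ZZ$. We do not compare our structure with those of \cite{Sh,GY} in the cases where these are defined.

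The proof rests on a simple picture. A cochain with $n$ inputs and $m$ outputs is an $n\times m$ grid. A natural operation places smaller grids inside it, as subdivided rectangles. Two rectangles lie side by side, or one above the other, or they cross, and in the last case one cochain is applied before the other. These are the three ways of separating two little $3$-cubes.

Several tools come from earlier work. We totalize coloured operads as McClure--Smith \cite{MS} and Batanin--Berger \cite{BB} do, and \S\ref{secU} uses the lattice paths of \cite{BB}. The operad $\cN$ is an analogue of the operad of natural operations on Hochschild cochains \cite{BBM}; a related $E_3$-action on Davydov--Yetter complexes is given in \cite{BD}. Our recognition principle is a variant of Berger's complete graph method \cite{Be}, with acyclicity imposed one direction at a time as in \cite{BFV,BM}. Path counting and $\frac12$-props are due to Kontsevich and Markl--Voronov \cite{MaV}. The minimal model of $\Bi$ and the idea of special elements are due to Markl \cite{Ma1}.

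In \S1 we describe special graphs by configurations of rectangles. In \S2 we define $\cN$ and determine its homotopy type. Homotopy bialgebras and the $L_\infty$-structure are treated in \S3, and the full complex in \S4. In \S5 we give a formula for the bracket and an example. The Appendix contains the recognition principle.

\medskip
Throughout, $\KK$ is a commutative ring, differentials have degree $-1$, and signs follow the Koszul rule. Elements of $\Qo(m,n)$ have $m$ outputs and $n$ inputs. An \emph{$E_3$-operad} is a dg operad joined by a zigzag of quasi-isomorphisms to the singular chains of the little $3$-cubes operad $\mathcal{C}_3$. In \S\S1--3, operads have no operations of arity $0$, and bialgebras have neither unit nor counit. We write $[n]=\{0,\dots,n\}$ and $(a,b]=\{a+1,\dots,b\}$.

\section{Special graphs and configurations of rectangles}

In this section, we single out a class of operations built from a product, a coproduct and several cochains, and we find a basis for it.

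\subsection{Special graphs}

A \emph{graph} of biarity $(m,n)$ is a finite directed graph without directed cycles, with $n$ numbered input legs and $m$ numbered output legs. At each vertex, the incoming edges and the outgoing edges form non-empty linearly ordered sets. Vertices are \emph{white}, and then numbered $1,\dots,r$, or \emph{black}, and then of biarity different from $(1,1)$. Black vertices of biarity $(1,b)$ are \emph{products}, and those of biarity $(a,1)$ are \emph{coproducts}.

A \emph{path} is a directed path from an input leg to an output leg. Two paths with the same input are ordered by the edges along which they first separate. Two paths with the same output are ordered in the same way, reading backwards.

\begin{dei}
A graph is \emph{special} if there is exactly one path $p_{ij}$ from each input $i$ to each output $j$, and $p_{1j}<\dots<p_{nj}$ and $p_{i1}<\dots<p_{im}$ for all $i,j$. A graph is \emph{normal} if its black vertices are products and coproducts, and every edge between black vertices goes from a coproduct to a product.
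\end{dei}

Special graphs are connected, so they can be evaluated in a properad as well as in a prop. Both sides of each bialgebra relation are special. We use two elementary facts.

(S) Substituting a special graph for a vertex of $G$ does not change the set of paths or their orders. So the result is special if and only if $G$ is.

(F) There are finitely many graphs with $p$ paths and $r$ white vertices. Indeed, a black vertex on a path is the first point where some other path leaves it, or the last point where some other path joins it. So each path contains at most $2p$ black vertices.

\subsection{Configurations}

Consider strictly increasing maps $\alpha_v:[n_v]\to[n]$ and $\beta_v:[m_v]\to[m]$, with $m_v,n_v\geq1$, for $v=1,\dots,r$. The interval $I_v=(\alpha_v(0),\alpha_v(n_v)]$ is divided into the \emph{blocks} $(\alpha_v(k-1),\alpha_v(k)]$. In the same way, $\beta_v$ defines an interval $J_v$ divided into $m_v$ blocks.

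\begin{dei}
A \emph{configuration} of size $(m,n)$ consists of such maps and a strict partial order $\prec$ on $\{1,\dots,r\}$, subject to two conditions. Distinct $u,v$ are comparable if and only if the rectangles $I_u\times J_u$ and $I_v\times J_v$ meet. If $u\prec v$, then $I_u$ lies in one block of $I_v$ and $J_v$ lies in one block of $J_u$.
\end{dei}

\begin{lem}\label{conf}
Every special graph determines a configuration on its white vertices. This gives a bijection between normal special graphs and configurations.
\end{lem}

\begin{proof}
Let $v$ be a white vertex of a special graph and $j$ an output reachable from $v$. Two paths ending at $j$ that share an edge agree from that edge on, since otherwise splicing would give two paths with the same ends. So the paths ending at $j$ form a planar tree with leaves $1,\dots,n$ in this order, and this tree contains all incoming edges of $v$. The inputs that reach the successive incoming edges of $v$ therefore form consecutive intervals. This defines $\alpha_v$, and $\beta_v$ is defined dually. The path $p_{ij}$ goes through $v$ exactly when $(i,j)\in I_v\times J_v$. Put $u\prec v$ if $v$ is reachable from $u$. In that case all inputs that reach $u$ reach one and the same incoming edge of $v$, and dually. So we have a configuration.

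Conversely, let $x$ be a configuration. Adjoin the input $i$ as a minimal element with rectangle $\{i\}\times(0,m]$, and the output $j$ as a maximal element with rectangle $(0,n]\times\{j\}$. Each has one block in each direction and is comparable with the elements whose rectangles it meets. Write $\lessdot$ for the covering relation. Whenever $u\lessdot v$, draw a \emph{strand} from the outgoing edge of $u$ whose block contains $J_v$ to the incoming edge of $v$ whose block contains $I_u$.

If $u,u'\lessdot v$ are distinct, they are incomparable and $J_u\cap J_{u'}\supset J_v$, so $I_u\cap I_{u'}=\emptyset$. This orders the strands arriving at an edge. If there are several, merge them by one product vertex. Dually, split the strands leaving an edge by one coproduct vertex. Call the result $G(x)$.

The elements between the input $i$ and the output $j$ are those whose rectangle contains $(i,j)$, and they form a chain. Hence every edge carries a strand, and there is exactly one path from $i$ to $j$. The paths are correctly ordered by construction. So $G(x)$ is normal and special, with configuration $x$.

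Finally, any normal special graph consists of strands between white vertices and legs. By uniqueness of paths, there is one strand from $u$ to $v$ if $u\lessdot v$, and none otherwise. The orders of the strands are forced. So the graph is $G(x)$ for its configuration $x$.
\end{proof}

Configurations span a coloured operad $\Conf$ whose colours are the pairs $(m,n)$ with $m,n\geq1$; the colour of the $v$-th argument is $(m_v,n_v)$. The composite $x\circ_v x'$ is the configuration of the graph obtained by substituting $G(x')$ for $v$ in $G(x)$. Explicitly, $v$ is replaced by the elements $w$ of $x'$, with maps $\alpha_v\alpha'_w$ and $\beta_v\beta'_w$, and pairs whose rectangles meet inherit their order from $x$ or $x'$.

Let $\gamma:\Bi\to\Qo$ be a morphism. We evaluate products and coproducts as iterates of the product and the coproduct of $\gamma$. By (S), the bialgebra relations preserve the configuration of a special graph. They also bring any such graph to normal form: rewriting a binary product followed by a binary coproduct increases the number of binary vertices, so the process stops by (F). Hence the value of a special graph made of white vertices, products and coproducts depends only on its configuration. Thus \emph{the complexes $\Qo(m,n)$ form an algebra over $\Conf$}.

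\section{The operad of natural operations}

In this section, we pass from $\Conf$ to an ordinary dg operad and prove that it is an $E_3$-operad.

\subsection{Totalization}\label{tot}

Let $e_c$ be a symbol of degree $-m-n$ for each colour $c=(m,n)$. For a coloured dg operad $\mathsf O$, put
$$
\Tot\,\mathsf O(r)=\prod_c\ \bigoplus_{c_1,\dots,c_r}\mathsf O(c_1,\dots,c_r;c)\ot\Hom(\KK e_{c_1}\ot\dots\ot\KK e_{c_r},\KK e_c).
$$
This is a dg operad, and it acts on $\prod_c A(c)\ot e_c$ for any $\mathsf O$-algebra $A$. Suppose that $\delta\in\Tot\,\mathsf O(1)$ has degree $-1$ and $d\delta+\delta^2=0$. Then the operad with the twisted differential $d+[\delta,-]$ acts on the complex with differential $d+\delta$.

Products over $c$ are completely filtered by $m+n$. So a filtered map between such complexes is a quasi-isomorphism as soon as it is one on each graded piece. We use this without further comment.

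The unary operations of $\Conf$ are the pairs $(\alpha,\beta)$ of injections. Let $d^i$ denote the cofaces, put $\delta'=\sum_i(-1)^id^i$, and let $\delta=\delta'\ot1+1\ot\delta'$. The configuration $(d^i,\mathrm{id})$ with $i$ inner multiplies two adjacent inputs. For $i$ extreme, it multiplies the outputs by the iterated coproduct of the first or last input. The pairs $(\mathrm{id},d^j)$ are dual. Therefore
$$
C(\gamma)=\Big(\prod_{m,n\geq1}\Qo(m,n)\ot e_{(m,n)},\ d_\Qo+\delta\Big)
$$
is the \emph{Gerstenhaber--Schack complex} of $\gamma$.

\begin{dei}
The operad $\cN$ is $\Tot\,\Conf$, twisted by $\delta$.
\end{dei}

Its differential has a \emph{simplicial} part, which deletes a point from some $\alpha_v$ or $\beta_v$, and a \emph{cosimplicial} part, which applies a coface to all the $\alpha_v$ or to all the $\beta_v$.

\subsection{The one-dimensional operad}

Apply the same construction to the operad with colours $n\geq1$ whose operations are arbitrary tuples of strictly increasing maps $\alpha_v:[n_v]\to[n]$. Take $e_n$ of degree $-n$ and twist by $\delta'$. We obtain a dg operad $\cZ(r)=\prod_n\cZ^n(r)$. It contains the Alexander--Whitney product $\cup$, the signed sum over $p,q\geq1$ of the pairs $(\{0,\dots,p\},\{p,\dots,p+q\})$ of output colour $p+q$. This is an associative cycle of degree $0$. Here and below we identify an injection with its image.

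Let $P,R$ be relations on $\{1,\dots,r\}$ that are \emph{acyclic}, that is, without directed cycles. Let $\cZ(P,R)\subset\cZ(r)$ be the subcomplex defined by the conditions
\begin{align*}
uPv&\ \Longrightarrow\ \max\alpha_u\leq\min\alpha_v,\\
uRv&\ \Longrightarrow\ \text{no point of $\alpha_v$ lies strictly between $\min\alpha_u$ and $\max\alpha_u$.}
\end{align*}
No compatibility between $P$ and $R$ is assumed.

\begin{lem}\label{acyclic}
The homology of $\cZ(P,R)$ is $\KK$, in degree $0$. It is generated by the iterated product $\cup$ taken along any linear order extending $P$. The inclusion $\cZ(P,R)\subset\cZ(r)$ is a quasi-isomorphism, and $H(\cZ)\cong\Com$.
\end{lem}

\begin{proof}
Fix $n$. Consider $\cZ^n(P,R)$ with the simplicial differential, graded by $\sum n_v$, and filter it by $\sum_v(\max\alpha_v-\min\alpha_v)$. In the associated graded complex the endpoints are fixed, and the differential deletes interior points. Suppose that some $\alpha_v$ has endpoints at distance at least $2$, and take such a $v$ minimal for $R$. Then any given point between these endpoints may be added to $\alpha_v$ or removed from it without affecting the conditions. So this graded piece is acyclic.

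The remaining tuples consist of unit edges $\alpha_v=\{f(v)-1,f(v)\}$. Hence the homology is concentrated in degree $r$. It is the free module $D^n(P)$ on the maps $f:\{1,\dots,r\}\to\{1,\dots,n\}$ with $f(u)<f(v)$ whenever $uPv$. Since $r$ is the lowest degree, we get a quasi-isomorphism
\begin{equation}\label{proj}
\cZ^n(P,R)\longrightarrow D^n(P),
\end{equation}
compatible with cofaces and with the inclusion into the case $P=R=\emptyset$.

In that case, (\ref{proj}) is the $r$-th tensor power of the map sending an edge $\{a,b\}$ to the sum of the unit edges between $a$ and $b$. As $D^n(P)\subset D^n(\emptyset)$, this computes the cofaces in general. The inner coface $d^i$ splits the fibre $f^{-1}(i)$ in two in all possible ways, and the extreme cofaces add an empty fibre. Put $D^0(P)=0$, and let the codegeneracies delete a fibre if it is empty and give $0$ otherwise. Then $D^\bullet(P)$ is a cosimplicial module, and its normalized complex is spanned by the surjective maps $f$.

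A surjection $f$ labels an $n$-dimensional cell of the braid arrangement in $\mathbb R^r$, on which $x_u<x_v$ exactly when $f(u)<f(v)$. The cells that occur are those of the non-empty open convex cone $\{x: x_u<x_v\text{ for }uPv\}$. The normalized complex is the cellular complex computing the compactly supported cohomology of this cone. That cohomology is $\KK$ for $n=r$, generated by any bijective $f$, and it maps isomorphically to that of $\mathbb R^r$. Under (\ref{proj}), an iterated product goes to a bijective $f$, up to sign.

Finally, write $(1|2)$ and $(2|1)$ for the two bijections when $r=2$. Transposing two edges costs a sign, so $\cup-\cup^\op$ goes to $\pm((1|2)+(2|1))$. This is the coboundary of the constant map, up to sign. So $\cup$ is commutative in homology, and $H(\cZ)\cong\Com$.
\end{proof}

\subsection{The homotopy type of $\cN$}

We use the posets $\cA(r)$ and the homotopy colimit $h$ of the Appendix. An element of $\cA(r)$ is a triple $a=(P_1,P_2,P_3)$ of acyclic relations such that any two distinct elements are related by at least one $P_i$.

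Let $\cW(r)=\prod_{m,n}\cZ^n(r)\ot\cZ^m(r)$. This is the totalization of the coloured operad of arbitrary families $(\alpha_v,\beta_v)$, twisted by $\delta$. Put
$$
X(a)=\prod_{m,n}\cZ^n(P_1,P_3)\ot\cZ^m(P_2,P_3^\op)\ \subset\ \cW(r).
$$
Take a family $(\alpha_v,\beta_v)$ occurring in $X(a)$. If the rectangles of $u$ and $v$ meet, then $u,v$ are related by neither $P_1$ nor $P_2$, so we may assume $uP_3v$. The conditions then say that $I_u$ lies in a block of $I_v$ and $J_v$ in a block of $J_u$. Let $\prec$ be the restriction of $P_3$ to such pairs. It is transitive, because $u\prec w\prec v$ implies that the rectangles of $u$ and $v$ both contain $I_u\times J_v$, and $P_3$ is acyclic. We obtain a configuration, and so an injective map $X(a)\to\cN(r)$.

The image of $\cup\ot\cup$ is the \emph{cup product} $\smile$, which places two rectangles corner to corner. For a bialgebra $B$ and cochains $f,g$ of biarities $(m,n)$ and $(m',n')$, it reads
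\begin{multline*}
(f\smile g)(a_1,\dots,a_n,b_1,\dots,b_{n'})\\
=\pm\, f(a'_1,\dots,a'_n)\cdot\Delta^{(m)}(b'_1\cdots b'_{n'})\ \ot\ \Delta^{(m')}(a''_1\cdots a''_n)\cdot g(b''_1,\dots,b''_{n'}),
\end{multline*}
where $\Delta a=a'\ot a''$ and $\Delta^{(m)}:B\to B^{\ot m}$ is the iterated coproduct.

\begin{thm}\label{thmN}
The dg operad $\cN$ is an $E_3$-operad, and $\smile$ generates $H_0(\cN(2))$. For every dg prop(erad) $\Qo$ and every morphism $\gamma:\Bi\to\Qo$, the complex $C(\gamma)$ is an $\cN$-algebra, naturally in $(\Qo,\gamma)$.
\end{thm}

\begin{proof}
The action was constructed in \S\ref{tot}. We check the hypotheses of Proposition~\ref{recog}.

Under composition, $\alpha_v$ is replaced by subsets $\alpha_v\alpha'_w$ of it. So the conditions defining $\cZ(P,R)$ are inherited, and $X(a)\circ_vX(b)\subset X(a\circ_vb)$. The maps $X(a)\to\cN(r)$ are compatible with inclusions, permutations and compositions. They send $\delta$ to $\delta$, so they are chain maps.

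The maps (\ref{proj}) are quasi-isomorphisms of bounded complexes of free modules, so they may be tensored. By the proof of Lemma~\ref{acyclic} and the K\"unneth formula, each inclusion $X(a)\subset\cW(r)$ is a quasi-isomorphism, and $H(\cW)\cong\Com$, generated by $\cup\ot\cup$.

It remains to see that $hX\to\cN$ is a quasi-isomorphism. Since $\cA(r)$ is finite, $h$ commutes with products, and we may fix the size $(m,n)$. By Lemma~\ref{cover}, it suffices to show that for each configuration $x$ the poset $\cA_x$ of those $a$ with $x\in X(a)$ is contractible. Define $uP_1^xv$ by $\max\alpha_u\leq\min\alpha_v$, and $uP_2^xv$ by $\max\beta_u\leq\min\beta_v$. These relations are acyclic. If $(P_1,P_2,P_3)\in\cA_x$, then $P_1\subset P_1^x$, $P_2\subset P_2^x$, and $P_3$ contains $\prec$. Two disjoint rectangles are related by $P_1^x$ or $P_2^x$, so $(P_1^x,P_2^x,\prec)$ belongs to $\cA_x$. The inequalities
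\begin{equation}\label{zig}
(P_1,P_2,P_3)\ \geq\ (P_1^x,P_2^x,P_3)\ \leq\ (P_1^x,P_2^x,\prec)
\end{equation}
hold in $\cA_x$ and contract it to this element.

Finally, $\cup\ot\cup$ generates the homology of $X(a)$ when $P_1=P_2=\{(1,2)\}$ and $P_3=\emptyset$. So $\smile$ generates $H_0(\cN(2))$.
\end{proof}

\section{Homotopy bialgebras and the $L_\infty$-structure}

In this section, we extend Theorem~\ref{thmN} to homotopy bialgebras and identify the underlying $L_\infty$-algebra. We need a minimal model over $\ZZ$ whose differential consists of special graphs. Its construction follows \cite{Ma1,MaV}; we give the proof because we also need a version with white vertices.

\subsection{The quadratic differential}

Let $\Xi$ be the free $\mathbb S$-bimodule on generators $\xi_{m,n}$ of degree $m+n-3$, for $m,n\geq1$ and $m+n\geq3$. The free prop $\mathcal F(\Xi)$ has a basis of black graphs, up to sign. The \emph{black degree} of any graph is the sum of the degrees of its black vertices.

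On $\xi_{1,n}$ and $\xi_{m,1}$, let $\p_0$ be Stasheff's differential. Let $T(1,n)$ and $T(m,1)$ be the resulting complexes of planar trees. They are the cellular chain complexes of associahedra.

For $m,n\geq2$, let $T(m,n)$ be spanned by graphs of two kinds. A graph of the first kind is a planar tree of products followed by a planar tree of coproducts. Contracting its central edge gives a graph of the second kind. This contraction is an operator $\kappa$ of degree $1$, which commutes with grafting in the graded sense. Put
$$
\p_0\xi_{m,n}=c-\kappa\p_0c,\qquad c=\xi_{m,1}\circ\xi_{1,n}.
$$
Then $\p_0\kappa+\kappa\p_0=\mathrm{id}$ on graphs of the first kind. Hence $\p_0^2=0$, and $T(m,n)$ is the cone of an identity map, so it is acyclic. In all cases $\p_0\xi_{m,n}$ is a signed sum of all the special black graphs with two vertices.

\begin{lem}\label{half}
Let $\p_0$ act on the black vertices of graphs with $r$ white vertices. The homology is concentrated in black degree $0$. It has a basis given by the normal graphs, with each product and coproduct replaced by a fixed binary tree.
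\end{lem}

\begin{proof}
Call an edge between black vertices \emph{reducible} if it is the only outgoing edge of its source or the only incoming edge of its target. Contracting such an edge creates no directed cycle. It does not change which of the other edges are reducible, because no black vertex has biarity $(1,1)$. Contracting all reducible edges gives the \emph{reduction} of the graph.

The operator $\p_0$ expands a vertex by a reducible edge, so it preserves the reduction. The graphs with a given reduction are obtained by substituting a basis element of $T(a,b)$ for each black vertex of biarity $(a,b)$. They span the tensor product of these complexes. This is acyclic unless all black vertices of the reduction are products or coproducts, which means that the reduction is normal. In that case the homology is $\KK$, in black degree $0$.
\end{proof}

\subsection{A special minimal model}

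\begin{pro}\label{model}
There is a differential $\p$ on $\mathcal F(\Xi)$, defined over $\ZZ$, such that $\p\xi_{m,n}-\p_0\xi_{m,n}$ is a combination of special graphs with at least three vertices, and $\Bi_\infty=(\mathcal F(\Xi),\p)$ is a resolution of $\Bi$.

Let $\Gr$ be the coloured dg operad spanned by special graphs, where $\p$ acts on black vertices and composition is substitution into white vertices. Then the projection $\Gr\to\Conf$, which kills graphs of positive black degree, is a quasi-isomorphism.
\end{pro}

\begin{proof}
We argue by induction on $m+n$. For $m=1$ or $n=1$ take $\p=\p_0$, and let $\p\xi_{2,2}$ be the compatibility relation between product and coproduct. Let now $m,n\geq2$ and $m+n\geq5$. Write $\Gamma^{\geq k}$ for the span of the special black graphs of biarity $(m,n)$ with at least $k$ vertices.

Apply Lemma~\ref{conf} to such a graph with all vertices painted white. A vertex of biarity $(a,b)$ has $a\leq m$ and $b\leq n$, and if both are equalities then any other vertex would have biarity $(1,1)$. So $\Gamma^{\geq2}$ involves only earlier generators, and $\p$ is a differential on it. The element $y=\p(\p_0\xi_{m,n})$ is a cycle in $\Gamma^{\geq4}$.

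By (S), special graphs span a direct summand for $\p_0$. By Lemmas~\ref{conf} and~\ref{half}, its homology is generated by one binary graph $g$. The part of $y$ with fewest vertices is a $\p_0$-cycle, and we remove it by subtracting a $\p$-boundary and a multiple of $g$. By (F), repeating this gives $y=\p z+cg$ with $z\in\Gamma^{\geq3}$, where $c=0$ unless $y$ has degree $0$. In degree $0$ the sum of the coefficients vanishes on $\p$-boundaries, since each bialgebra relation is a difference of two graphs. It therefore vanishes on $y$, and again $c=0$. Put $\p\xi_{m,n}=\p_0\xi_{m,n}-z$.

By (S), $\p$ preserves the number of paths. Fix this number and $r$, and filter by the number of black vertices. The filtration is finite by (F), and the first differential of its spectral sequence is $\p_0$. By Lemma~\ref{half}, the homology of $\p$ is concentrated in black degree $0$, where it is free on the normal graphs. It is also the span of the graphs with binary black vertices modulo the bialgebra relations. For $r=0$ this proves the first claim. The special summand gives the second, by Lemma~\ref{conf}.
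\end{proof}

Since special graphs are connected, the connected part of $\Bi_\infty$ is a minimal model of the properad of bialgebras. We use the same notation for both.

\subsection{The deformation complex}

We recall the result of \cite[\S\S7.3--7.4, 8.2]{MV}, in characteristic zero. Let $\gamma:(\mathcal F(E),\p)\to\Qo$ be a morphism from a quasi-free prop(erad). Then $s^{-1}\Hom^{\mathbb S}(E,\Qo)$ is an $L_\infty$-algebra. Up to Koszul signs, the value of its $r$-th operation on $f_1,\dots,f_r$ at a generator $\xi$ is the sum over all ways of applying $f_1,\dots,f_r$ to distinct vertices of $\p\xi$ and $\gamma$ to the others. The first operation also contains $d_\Qo$. This $L_\infty$-algebra controls the deformations of $\gamma$. For a morphism out of a given prop(erad), it is independent of the cofibrant quasi-free resolution, up to quasi-isomorphism.

To include the component of biarity $(1,1)$, we use the plus construction of \cite{Me}, see also \cite{GY}. Adjoin a generator $t=\xi_{1,1}$ of degree $-1$ to obtain $\Xi^+$, and put
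$$
\p^+t=-t^2,\qquad \p^+\xi=\p\xi-[t,\xi].
$$
Here $[t,-]$ is the derivation that attaches $t$ to each output leg and, with the commutator sign, to each input leg. Then $(\p^+)^2=0$, and $\p^+$ consists of special graphs. Extend a morphism $\gamma:\Bi_\infty\to\Qo$ by $\gamma(t)=0$. We obtain an $L_\infty$-structure on $s^2C(\gamma)$, where $C(\gamma)=\prod_{m,n\geq1}\Qo(m,n)\ot e_{(m,n)}$. The part with $m+n\geq3$ is the deformation complex of $\gamma$ in the sense of \cite{MV}.

These operations are elements $\lambda_r\in\Tot\,\Gr(r)$ of degree $3r-4$, apart from the term $d_\Qo$. Namely, $\lambda_r$ is the signed sum over all ways of painting $r$ vertices of the $\p^+\xi_{m,n}$ white and numbering them, with all vertices $t$ painted.

The $L_\infty$-relations hold in $\Tot\,\Gr$ itself. To see this, evaluate them in the prop obtained by freely adjoining $r$ cycles to $\Bi_\infty$, where distinct graphs are linearly independent. They have integer coefficients, so they hold over any $\KK$. In particular $\p\lambda_1+\lambda_1^2=0$.

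\begin{dei}
The operad $\cN_\infty$ is $\Tot\,\Gr$, twisted by $\lambda_1$.
\end{dei}

Let $\cL$ be the quasi-free operad, with generators $\ell_r$ of degree $3r-4$ for $r\geq2$, whose algebras are the complexes $C$ with an $L_\infty$-structure on $s^2C$. The remaining relations say that $\ell_r\mapsto\lambda_r$ is a morphism $\lambda:\cL\to\cN_\infty$.

The next lemma is a sharper form, for our model, of the identification of the differential in \cite[\S9.3]{MV}.

\begin{lem}\label{linear}
After changing the signs of some generators $\xi_{m,n}$, the image of $\lambda_1$ in $\Tot\,\Conf(1)$ is $\delta$.
\end{lem}

\begin{proof}
For degree reasons, the image $\bar\lambda_1$ raises $m+n$ by one. So it is a combination of the cofaces $(d^i,\mathrm{id})$ and $(\mathrm{id},d^j)$. Call their coefficients $a_i^{m,n}$ and $b_j^{m,n}$, where $(m,n)$ is the output colour.

For $m=1$ only the $A_\infty$-operad is involved, and we get the Hochschild differential. So $a_i^{1,n}=\pm(-1)^i$, with a sign independent of $i$. An inner coface is the configuration of only one special graph, which has two vertices and arises once in $\lambda_1$. Hence $b_1^{m,n}=\pm1$ for $m\geq2$. The coefficient of $(d^i,d^1)$ in $\bar\lambda_1^2=0$ gives
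$$
a_i^{m+1,n}\,b_1^{m+1,n-1}+b_1^{m+1,n}\,a_i^{m,n}=0 .
$$
By induction on $m$, we get $a_i^{m,n}=\pm(-1)^i$ with a sign independent of $i$. The same holds for the $b_j^{m,n}$, by symmetry.

Thus $\bar\lambda_1$ differs from $\delta$ by one sign on each edge of the grid of colours. Both elements square to zero, so the product of these signs around every square is $1$. The grid is simply connected, so the signs are removed by rescaling its vertices.
\end{proof}

We fix such a choice of signs from now on.

\subsection{Comparison of the two structures}

\begin{thm}\label{thmL}
\begin{itemize}
\item[(i)] The projection $\cN_\infty\to\cN$ is a quasi-isomorphism, so $\cN_\infty$ is an $E_3$-operad. It acts naturally on $C(\gamma)$ for every morphism $\gamma:\Bi_\infty\to\Qo$, and the part with $m+n\geq3$ is an ideal. If $\gamma$ factors through $\Bi$, this is the action of Theorem~\ref{thmN}.
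\item[(ii)] The $L_\infty$-structure of Merkulov and Vallette is the restriction of this action along $\lambda:\cL\to\cN_\infty$. The class of $\lambda_2$ generates $H_2(\cN_\infty(2))\cong\KK$.
\item[(iii)] If $\KK$ is a field of characteristic zero, every morphism $\cL\to\cN_\infty$ sending $\ell_2$ to a cycle homologous to $\lambda_2$ is homotopic to $\lambda$. Hence the deformation $L_\infty$-algebra is the one underlying the $E_3$-algebra.
\end{itemize}
\end{thm}

\begin{proof}
(i) By Lemma~\ref{linear}, the projection is a morphism of dg operads. A component of $\lambda_1$ from $(m',n')$ to $(m,n)$ has black degree $m+n-m'-n'-1$, so $\lambda_1$ strictly raises $m+n$. Filter by the size of the output colour, and then by the sizes of the finitely many possible input colours. The graded differential is $\p$, and Proposition~\ref{model} applies. The action comes from evaluating graphs in $\Qo$. A special graph of biarity $(1,1)$ has only vertices of biarity $(1,1)$, which gives the claim about the ideal.

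(ii) The first assertion holds by construction. The space $\mathcal C_3(2)$ is homotopy equivalent to $S^2$, so $H_2(\cN(2))\cong\KK$. Project $\cN(2)$ onto its factor of size $(1,1)$. This quotient complex is free on the two configurations $1\prec2$ and $2\prec1$, both of degree $2$. Since $\p^+t=-t^2$, each occurs in $\lambda_2$ with coefficient $\pm1$. So a linear form on $H_2(\cN(2))$ takes the value $\pm1$ on $[\lambda_2]$, which is therefore a generator.

(iii) Construct a homotopy $\cL\to\cN_\infty[\tau,d\tau]$ by induction on the generators. The obstruction to defining it on $\ell_r$ lies in $H_{3r-4}(\cN_\infty(r))$; equivariance is obtained by averaging. For $r=2$ the obstruction vanishes by assumption. The homology of $\mathcal C_3(r)$ vanishes above degree $2r-2$ \cite{Co}, and $3r-4>2r-2$ for $r\geq3$. So there are no further obstructions.

The $L_\infty$-algebra underlying an $E_3$-algebra is defined by a morphism from $\cL$ sending $\ell_2$ to the fundamental class of $S^2$. By (ii) over $\ZZ$, the class $[\lambda_2]$ is the fundamental class up to sign, and the sign can be changed by reflecting one coordinate of the cubes.
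\end{proof}

\section{Bialgebras with unit and counit}\label{secU}

In this section, $\Qo$ is a dg prop with components $\Qo(m,n)$ for $m,n\geq0$, and $\gamma$ is a bialgebra in $\Qo$ with unit and counit. Operads now have operations of arity $0$.

Inserting the unit and applying the counit make $\Qo(\bullet,\bullet)$ bicosimplicial. The \emph{full Gerstenhaber--Schack complex} $\widehat C(\gamma)$ is the normalized total complex, formed with products, over all $m,n\geq0$. Its part $\widehat C^{\geq1}(\gamma)$ with $m,n\geq1$ is a subcomplex of $C(\gamma)$. This inclusion is a quasi-isomorphism by the normalization theorem. Rectangles may now have width zero, so we must record the order of coinciding sides.

\subsection{Admissible pairs of words}

A \emph{word} of type $(n_1,\dots,n_r;n)$ is a string containing $n$ bars and $n_v+1$ copies of each letter $v$. Words form the lattice path operad of \cite{BB}, whose category of unary operations is $\Delta$. To form $x\circ_vy$, cut $y$ at its bars and substitute the pieces for the successive occurrences of $v$ in $x$. Counting the bars before each occurrence of $v$ defines a weakly increasing map $\alpha_v:[n_v]\to[n]$.

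Consider a pair of words, of types $(n_1,\dots,n_r;n)$ and $(m_1,\dots,m_r;m)$. Let $I_v$ be the stretch of the first word from the first $v$ to the last. Its \emph{blocks} are the open stretches between consecutive occurrences of $v$. Define $J_v$ likewise in the second word. Write $u\prec v$ if $I_u$ lies in a block of $I_v$ and $J_v$ lies in a block of $J_u$. This is a strict partial order. The pair is \emph{admissible} if any two incomparable letters are \emph{separated}, meaning that $I_u\cap I_v=\emptyset$ or $J_u\cap J_v=\emptyset$.

We adjoin inputs and outputs as before. For the input $i$, the stretch $I$ is the $i$-th bar of the first word, and $J$ is the whole second word, regarded as one block. Outputs are dual. The strand rule of Lemma~\ref{conf} then attaches a graph $G(z)$ to each admissible pair $z$. An incoming edge without a strand receives the unit, and an outgoing edge without a strand receives the counit.

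\begin{lem}\label{words}
Admissible pairs form a coloured operad, which acts on the $\Qo(m,n)$ through the graphs $G(z)$.
\end{lem}

\begin{proof}
Let $z=x\circ_vy$, with $x,y$ admissible pairs. Call the letters of $y$ \emph{inner}, and the other letters, inputs and outputs of $x$ \emph{outer}. The relative position of two inner letters, or of two outer elements, is unchanged in $z$.

Let $u$ be outer and $w$ inner. If $u$ and $v$ are separated, so are $u$ and $w$. Suppose $u\prec v$, with $I_u$ in the $k$-th block of $I_v$. In $z$, the stretch $I_u$ sits at the place of the $k$-th bar of the first word of $y$, and $J_w$ lies in a block of $J_u$. So $u\prec w$ if the input $k$ of $y$ precedes $w$, and otherwise $u,w$ are separated. The case $v\prec u$ is dual. Hence $z$ is admissible.

It follows that the covering relations of $z$ are:
\begin{itemize}
\item[(a)] those of $x$ not involving $v$, and those of $y$ between inner letters;
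\item[(b)] $u\lessdot w$, where $u\lessdot v$ at the incoming edge $k$ and $k\lessdot w$ in $y$, and the dual relations;
\item[(c)] $u\lessdot u'$, where $u\lessdot v\lessdot u'$ at the edges $k$ and $l$, and $k\lessdot l$ in $y$.
\end{itemize}
For (c), note that if $u\prec v\prec u'$ and $u\prec q\prec u'$, then $I_q\supset I_u$ and $J_q\supset J_{u'}$. So an outer $q$ with this property is comparable with $v$.

Now substitute $G(y)$ for $v$ in $G(x)$. At each edge of $v$, an iterated product is followed by an iterated coproduct. The bialgebra axioms, including those for the unit and counit, replace this by one strand for each pair of an incoming and an outgoing strand, ordered lexicographically. The resulting strands are (a)--(c), in the order of the stretches in $z$. So the value of the substituted graph is that of $G(z)$.
\end{proof}

For acyclic relations $P,R$, let $L^n(P,R)$ be the set of words with $n$ bars such that every $u$ precedes every $v$ whenever $uPv$, and no $v$ lies between two $u$'s whenever $uRv$. This is an $r$-fold simplicial set: faces delete an occurrence of a letter, and degeneracies double it.

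\begin{lem}\label{acyclic2}
The augmentation $C_*(L^n(P,R))\to\KK$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
We use unnormalized chains and induction on $r$, the case $r=0$ being trivial. We may assume $P$ transitive. Choose $u$ minimal for $R$, and put $S=\{v:uRv\}$. Let $L'$ be the set of words on the other letters satisfying the restricted conditions.

For $w\in L'$, consider the gaps of $w$ that come after all $P$-predecessors of $u$ and before all its $P$-successors. They form a non-empty interval, by transitivity. The occurrences of letters of $S$ inside this interval cut it into classes. A word of $L^n(P,R)$ over $w$ is obtained by putting all the $u$'s into the gaps of one class. So, in the direction of $u$, these words form a disjoint union of standard simplices, one for each class. Hence $C_*(L^n(P,R))$ is quasi-isomorphic to the complex $Y$ spanned by the pairs formed by a word $w$ and a class.

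Forgetting the class gives a surjection $Y\to C_*(L')$. Its kernel has a basis of differences of adjacent classes. These correspond to the pairs $(w,o)$, where $o$ is an occurrence of some $v\in S$ inside the interval. The face deleting $o$ sends $(w,o)$ to zero, and all other faces keep $o$. So the kernel is a direct sum over $v\in S$.

On the summand of $v$, suppose that $o$ has index $p$ among the occurrences of $v$, counted from $0$. Double $o$, keep the left copy as the distinguished one, and multiply by $(-1)^{p+1}$. By the simplicial identities, this is a contracting homotopy for the differential in the direction of $v$. So the kernel is acyclic, and we conclude by induction.
\end{proof}

\subsection{The action on the full complex}

Totalize the operad of admissible pairs as in \S\ref{tot}, with two normalizations. Divide by the pairs that are degenerate in some letter, and keep the elements of the quotient that are killed by all codegeneracies of the output. This is the condensation of \cite{BB}. Composition is well defined, since a degeneracy in an argument acts as a codegeneracy on the element inserted there. Twisting by $\delta$ gives a dg operad $\cU$ acting on $\widehat C(\gamma)$. The signed sum of the words $1|\cdots|1\,2|\cdots|2$, taken in both factors, is again the cup product. The empty pair is its unit.

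\begin{thm}\label{thmU}
\begin{itemize}
\item[(i)] The operad $\cU$ is an $E_3$-operad, with arity $0$ included. Thus $\widehat C(\gamma)$ is naturally a unital $E_3$-algebra, whose product is the cup product.
\item[(ii)] In positive arities there is a quasi-isomorphism of operads $\rho:\cU\to\cN$ such that $\widehat C^{\geq1}(\gamma)$ is a $\cU$-subalgebra of both $\widehat C(\gamma)$ and $C(\gamma)$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Let $\widehat\cW$ be defined like $\cU$, using all pairs of words. For $a\in\cA(r)$, let $\widehat X(a)\subset\widehat\cW(r)$ be the subcomplex given by the pairs in $L^n(P_1,P_3)\times L^m(P_2,P_3^\op)$. These pairs are admissible, so $\widehat X(a)\subset\cU(r)$. The conditions are inherited under substitution, so $\widehat X(a)\circ_v\widehat X(b)\subset\widehat X(a\circ_vb)$.

Cosimplicial normalization is a natural direct summand, so it preserves levelwise quasi-isomorphisms. By Lemma~\ref{acyclic2}, $\widehat X(a)$ and $\widehat\cW(r)$ are quasi-isomorphic to the normalized complex of the constant bicosimplicial module $\KK$, which is $\KK$. Iterated cup products give generators, and permutations act trivially on the augmentation. Hence $H(\widehat\cW)\cong\Com$, and each inclusion $\widehat X(a)\subset\widehat\cW(r)$ is a quasi-isomorphism.

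For an admissible pair $x$, let $P_1^x$ and $P_2^x$ record which letters entirely precede which in the two words. Then (\ref{zig}) contracts the poset $\cA_x$ as before. So $h\widehat X\to\cU$ is a quasi-isomorphism, and Proposition~\ref{recog} applies.

(ii) Call a pair \emph{regular} if all $m_v,n_v\geq1$ and every block contains a bar, that is, all $\alpha_v,\beta_v$ are injective. For a regular admissible pair, these maps and $\prec$ form a configuration with the same graph. Let $\rho$ send the pair to this configuration, and send non-regular pairs to zero.

Suppose that all $m_v,n_v\geq1$ but the pair is not regular. A block that is minimal among those without a bar carries no strand, so the pair acts by zero on normalized cochains. Hence $\widehat C^{\geq1}(\gamma)$ is stable under $\cU$, which acts on it through $\rho$.

We check that $\rho(x\circ_vy)=\rho(x)\circ_v\rho(y)$, for $x$ a single pair and $y$ a normalized element of positive arity. If $m_v,n_v\geq1$ and $\alpha_v,\beta_v$ are injective, this holds term by term. If $m_v=0$ or $n_v=0$, both sides vanish. Otherwise, say, $\alpha_v(k-1)=\alpha_v(k)$, and the right side vanishes. The left side then depends linearly on the image of $y$ under the codegeneracy deleting the $k$-th bar, and it vanishes when that image is degenerate. Since $y$ is normalized, the left side is zero too. As $\rho(\delta)=\delta$, the map $\rho$ is a morphism of dg operads.

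The same rule, without the order $\prec$, defines a morphism $\widehat\cW\to\cW$. It sends $\widehat X(a)$ to $X(a)$ and preserves cup products, so each map $\widehat X(a)\to X(a)$ is a quasi-isomorphism. Applying $h$ shows that $\rho$ is one.
\end{proof}

\section{Examples}

\subsection{A formula for the bracket}

Put $c=\cup-\cup^\op\in\cZ(2)$. By Lemma~\ref{acyclic}, there are elements
$$
A\in\cZ(\emptyset,\{(2,1)\}),\qquad A'\in\cZ(\emptyset,\{(1,2)\}),\qquad T\in\cZ(2)
$$
with $dA=dA'=c$ and $dT=A-A'$. Up to signs, one may take Steenrod's $\cup_1$, its opposite, and $\cup_2$. Each term of
$$
A\ot A'-A'\ot A+c\ot T+T\ot c
$$
lies in some $X(a)$, once $c$ is expanded, and the sum is a cycle in $\cN(2)$. By (\ref{proj}), the components of $A$ and $A'$ with $n=1$ have coefficient $\pm1$. The argument of Theorem~\ref{thmL}(ii) shows that this cycle generates $H_2(\cN(2))$. So it computes the bracket of \cite{MV} on Gerstenhaber--Schack cohomology, up to sign, with no reference to a minimal model.

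\subsection{The symmetric bialgebra}\label{sharp}

Let $\KK$ be a field and $B=S(V)$, with $\dim V\geq2$. The Lie algebra $\mathfrak{gl}(V)$ acts on $B$ by biderivations, which are cocycles of biarity $(1,1)$. Their bracket is the commutator, up to sign, since $\p^+t=-t^2$. As $B$ is commutative and cocommutative, every coboundary has zero component in biarity $(1,1)$, in both $C(\gamma)$ and $\widehat C(\gamma)$. So the bracket is non-zero on the cohomology of both complexes. The analogous statement for Shoikhet's structure was left open in \cite{HL}.

Since $H_2(\mathcal C_4(2))=0$, this bracket vanishes on the homology of any $E_4$-algebra. Hence the $E_3$-structures above do not extend to $E_4$-structures in general.

\appendix
\section{A recognition principle for $E_3$-operads}

Everything in this appendix holds with or without operations of arity $0$.

Let $\cA(r)$ be the set of triples $a=(P_1,P_2,P_3)$ of acyclic relations on $\{1,\dots,r\}$ such that any two distinct elements are related, in some direction, by some $P_i$. Write $a\leq b$ if each relation of $a$ contains the corresponding relation of $b$. In the composite $a\circ_vb$, two elements of $b$ are related as in $b$, and an element of $b$ is related to the others as $v$ is in $a$. This makes $\cA$ an operad in finite posets.

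For a functor $X$ from $\cA(r)$ to complexes, let
$$
hX(r)=\bigoplus_{a_0<\dots<a_p}s^pX(a_0)
$$
be the usual bar model of its homotopy colimit. It preserves quasi-isomorphisms. Suppose that the $X(a)$ have a unit, actions of permutations, and natural compositions $X(a)\ot X(b)\to X(a\circ_vb)$ satisfying the operad axioms. Then the shuffle product makes $hX$ a dg operad. Compatible maps $X(a)\to\cO(r)$ to a dg operad give a morphism $hX\to\cO$, which vanishes for $p>0$.

\begin{lem}\label{cover}
Let $K$ be a bounded below complex with a basis. Let the $X(a)\subset K$ be subcomplexes spanned by basis elements and increasing with $a$. If the poset $\{a:x\in X(a)\}$ is contractible for every basis element $x$, then $hX\to K$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
Filter by the degree in $K$. The associated graded map is the direct sum, over $x$, of the augmentations of the chain complexes of these posets.
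\end{proof}

\begin{pro}\label{recog}
Let $\cO$ and $\cW$ be dg operads. Let $X(a)\subset\cW(r)$, for $a\in\cA(r)$, be subcomplexes that increase with $a$, contain the unit for $r=1$, and are compatible with permutations and compositions. Suppose that we are given compatible chain maps $X(a)\to\cO(r)$, and that
\begin{itemize}
\item[(i)] $H(\cW)\cong\Com$;
\item[(ii)] each inclusion $X(a)\subset\cW(r)$ is a quasi-isomorphism;
\item[(iii)] $hX\to\cO$ is a quasi-isomorphism.
\end{itemize}
Then $\cO$ is an $E_3$-operad.
\end{pro}

\begin{proof}
Let $C_*(\cA)$ be the chain operad of the nerve of $\cA$, and $\tau_{\geq0}\cW$ the connective cover of $\cW$. The hypotheses give quasi-isomorphisms of operads
$$
\cO\longleftarrow hX\longrightarrow C_*(\cA)\ot\cW\longleftarrow C_*(\cA)\ot\tau_{\geq0}\cW\longrightarrow C_*(\cA),
$$
where tensor products are taken arity by arity.

Let $\mathcal C'_3\subset\mathcal C_3$ be the suboperad of configurations of cubes with disjoint closures. Shrinking the cubes shows that this inclusion is a homotopy equivalence. Let $U_a\subset\mathcal C'_3(r)$ be the set of configurations in which the cube $u$ lies strictly below the cube $v$ in the $i$-th coordinate whenever $uP_iv$. It is open and convex in the endpoints of the cubes, and it is non-empty because each $P_i$ extends to a linear order. These sets cover $\mathcal C'_3(r)$, and $U_a\circ_vU_b\subset U_{a\circ_vb}$.

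Put $Y(a)=C_*(U_a)$. The augmentations give a quasi-isomorphism $hY\to C_*(\cA)$. If a singular simplex lies in some $U_a$, there is a least such $a$, consisting of all the separations that hold on the whole simplex. By Lemma~\ref{cover} and the theorem on small chains, $hY\to C_*(\mathcal C'_3)$ is a quasi-isomorphism as well.
\end{proof}

\end{document}
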